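# Spurious likelihood maxima and hidden convexity for low-frequency diffusion data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of the conductivity $f$ of a reflected diffusion with generator $\nabla\cdot(f\nabla)$ from observations at a fixed time lag. Giordano and Wang made the likelihood and its gradient computable, and left open whether the resulting algorithms converge globally. We show that in general they do not. In every smooth planar domain and at every lag, there are smooth conductivities for which the log-likelihood has arbitrarily many spurious basins, each enclosed by a barrier of height proportional to the sample size. The obstruction is topological and survives every refinement of the discretisation. On a suitable non-convex domain, the constant initialisation lies in such a basin, and the preconditioned Crank–Nicolson algorithm needs exponential time to leave it. We then show that the non-convexity can be removed. Replacing the pointwise logarithm of the heat kernel by its operator logarithm gives a contrast that is convex in $f$ in every dimension. Projected gradient descent on this contrast, started anywhere, is consistent for every bounded measurable conductivity. For $C^s$ conductivities known near the boundary, it attains the rate $n^{-s/(2s+2+d)}$ after $O(\log n)$ iterations.

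## 1. Introduction

A particle diffusing through an inhomogeneous medium carries information about that medium. Tracking experiments try to extract it from finitely many recorded positions
$$X^{(n)}=(X_0,X_D,\dots,X_{nD}).$$
The lag $D>0$ is usually dictated by the instrument. We keep it fixed as $n\to\infty$, which is the low-frequency regime.

The medium is a bounded domain $\mathcal O\subset\mathbb R^d$ with insulated boundary and conductivity $f:\mathcal O\to(0,\infty)$. Concentrations evolve by
$$\partial_tu=\nabla\cdot(f\nabla u)\ \text{ in }\mathcal O,\qquad \partial_\nu u=0\ \text{ on }\partial\mathcal O .$$
For smooth $f$, a single particle follows the reflected equation
$$dX_t=\nabla f(X_t)\,dt+\sqrt{2f(X_t)}\,dW_t+\nu(X_t)\,dL_t, \tag{1.1}$$
where $\nu$ is the inward normal and $L$ the boundary local time. The task is to recover $f$ from $X^{(n)}$.

### 1.1. Challenges

The invariant law is uniform for every $f$, so inference rests on the transition density $p_f$ at lag $D$ and on the log-likelihood
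$$\ell_n(f)=\sum_{i=1}^n\log p_f(X_{(i-1)D},X_{iD}).$$
Giordano and Wang [11] reduced the evaluation of $\ell_n$ and its gradient to an elliptic eigenvalue problem. This made gradient methods and the preconditioned Crank–Nicolson (pCN) algorithm [8] practical. In their experiments the samplers were insensitive to the starting point, while the optimiser was not. They singled out the global behaviour of gradient-based schemes as a difficult open problem.

Two questions arise. Does $\ell_n$ have traps that persist when both the sample and the discretisation are large? If so, is there another criterion, computable from the same eigenvalue problem, on which gradient descent always succeeds?

The first question cannot be settled within a parametric family, because a local maximum there may be a saddle in a larger family. One has to obstruct every path through the space of conductivities, including very rough ones.

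### 1.2. Main contributions

We answer both questions affirmatively.

- **The likelihood has traps.** For $d=2$, every domain and every lag, $\ell_n$ can have arbitrarily many spurious basins with barriers of order $n$. On a suitable domain the constant conductivity lies in one of them (Theorem 2.2). Monotone local optimisers never leave these basins, and pCN stays in them for an exponentially long time (Corollary 3.1).
- **The problem has a convex formulation.** In every dimension there is an explicit convex contrast whose only minimiser is the truth (Theorem 2.3).
- **Gradient descent on this contrast converges globally.** It is consistent for every bounded measurable conductivity. For smooth conductivities known near the boundary, it converges geometrically to statistical precision (Theorems 3.2 and 3.3).

### 1.3. Related literature and discussion

Gobet, Hoffmann and Reiß [12] found the minimax rates for $d=1$. In higher dimensions, Nickl [18] proved identifiability and posterior consistency. Alberti, Barnes, Jambhale and Nickl [1] obtained the rate $n^{-(s-1)/(2s+2+d)}$ in $L^1$ for $s>\max(2d-1,2+d/2)$. Both papers assume that $f$ is known near the boundary. We borrow from [1] the idea of approximating a coordinate function by finitely many eigenfunctions.

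The polynomial-time guarantees of [19, 3, 7] for other nonlinear inverse problems need an initialiser close to the truth. Bandeira, Maillard, Nickl and Wang [2] showed that cold starts can fail, using entropic barriers in regression models designed for that purpose. Our barriers lie in the likelihood itself and occur in a standard PDE model.

Wang [20] constructed globally computable estimators for the Darcy and Schrödinger problems by penalising the residual of the PDE. Energy functionals for elliptic coefficient identification go back to Kohn and Vogelius [16] and Knowles [15]. These methods use observed solutions of a steady-state equation. Here the heat kernel is seen at one lag, and its time derivative is not observed.

The convexity we use is Klein's trace inequality [6], which also underlies Mermin's uniqueness theorem for potentials in density functional theory [17]. What we add is its use for low-frequency inference, the coercivity estimates over rough conductivities, and the convergence theory.

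## 2. The likelihood surface and a convex substitute

Let $\mathcal O$ be bounded, connected and smooth, with unit volume. Unlike [11], we do not require convexity. Fix $f_{\min}>0$ and put
$$\mathcal F=\{f\in L^\infty(\mathcal O):f\ge f_{\min}\},\qquad \mathsf d(f,g)=\|\log f-\log g\|_\infty .$$
We write $\|\cdot\|$ for the $L^2$ norm on $\mathcal O$ or $\mathcal O^2$.

Let $A_f\ge0$ be the self-adjoint operator of the form $\mathcal E_f(u,v)=\int f\nabla u\cdot\nabla v$ on $H^1(\mathcal O)$. Its orthonormal eigenpairs are $(\lambda_{f,j},e_{f,j})$, with $0=\lambda_{f,0}<\lambda_{f,1}\le\cdots$. Put $R_f=(1+A_f)^{-1}$ and $P_{t,f}=e^{-tA_f}$. The kernel $p_{t,f}$ of $P_{t,f}$ is continuous on $\bar{\mathcal O}^2$ by De Giorgi–Nash theory, and $p_f=p_{D,f}$.

The data form a stationary Markov chain with transition density $p_{f_0}$, where $f_0\in\mathcal F$. For smooth $f_0$ this is model (1.1).

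### 2.1. Spurious basins of the likelihood

**Definition 2.1.** An open set $\mathcal B\subset\mathcal F$ is a *spurious basin with centre $f_*$* if $\inf_{f\in\mathcal B}\|p_f-p_{f_0}\|>0$ and there are $r,\Delta>0$ with the following properties. The set $\mathcal B$ contains the ball $\{\mathsf d(f,f_*)\le r\}$, and almost surely, for all large $n$,
$$\ell_n(f)\ge\ell_n(f_0)-n\Delta\quad\text{whenever }\mathsf d(f,f_*)\le r, \tag{2.1}$$
$$\ell_n(f)\le\ell_n(f_0)-3n\Delta\quad\text{whenever }f\notin\mathcal B,\ \mathsf d(f,\mathcal B)<r. \tag{2.2}$$
We call the set in (2.2) the *rim* of $\mathcal B$.

Every continuous path in $\mathcal F$ from $f_*$ to $f_0$ crosses the rim, and so loses at least $2n\Delta$ in log-likelihood. The path is not required to consist of smooth functions or to respect a prescribed upper bound.

**Theorem 2.2.** *Let $d=2$ and $f_{\min}>0$.*

*(i) For every $\mathcal O$, every $D>0$ and every $m\in\mathbb N$, there is a smooth $f_0>f_{\min}$ with at least $m$ pairwise disjoint spurious basins. Their centres are smooth, exceed $f_{\min}$, and agree with $f_0$ near $\partial\mathcal O$.*

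*(ii) For every constant $c>f_{\min}$ and every $\epsilon>0$, there are a smooth, multiply connected domain $\mathcal O$ and a smooth $f_0>f_{\min}$ with $\mathsf d(f_0,c)<\epsilon$ such that, for all sufficiently large $D$, the constant function $c$ is the centre of a spurious basin.*

*In both cases the basins remain spurious for every truth in a $\mathsf d$-neighbourhood of $f_0$.*

The proof is in Appendix A. The idea is to take four well-mixed compartments, joined in two pairs through two small junctions. The data reveal clearly which compartments are paired, but only weakly which pair uses which junction. In the plane, the two connections cannot be exchanged without a much larger change in $p_f$.

### 2.2. A convex contrast

The population log-likelihood $\iint p_{f_0}\log p_f$ takes the logarithm of the kernel pointwise. The logarithm of the operator $P_{t,f}$ is $-tA_f$, which is linear in $f$. This suggests defining
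$$Z(f)=\frac{\|p_f\|^2}{2D}=\frac1{2D}\sum_{j\ge0}e^{-2D\lambda_{f,j}},$$
$$\rho_f(x)=\int_{\mathcal O}|\nabla_xp_f(x,y)|^2\,dy=\sum_{j\ge1}e^{-2D\lambda_{f,j}}|\nabla e_{f,j}(x)|^2, \tag{2.3}$$
and the contrast
$$\Psi(f)=Z(f)+\int_{\mathcal O}f\rho_{f_0}.$$
The truth enters $\Psi$ only through the function $\rho_{f_0}$, which can be estimated from the data. Put
$$\mathsf S(g,f)=Z(f)-Z(g)+\int(f-g)\rho_g ,$$
so that $\Psi(f)-\Psi(f_0)=\mathsf S(f_0,f)$. Up to the factor $2D$, this is the generalised quantum relative entropy of $P_{2D,f_0}$ with respect to $P_{2D,f}$.

For $f_{\max}<\infty$, let $\mathcal F_{\max}=\{f\in\mathcal F:f\le f_{\max}\}$.

**Theorem 2.3.** *Let $d\ge1$ and $D>0$.*

*(i) $\mathsf S(g,f)\ge0$ for all $f,g\in\mathcal F$. Hence $\Psi$ is convex on $\mathcal F$, with subgradient $\rho_{f_0}-\rho_f$ at $f$.*

*(ii) For every $f_0\in\mathcal F_{\max}$ and $\epsilon>0$,*
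$$\inf\{\mathsf S(f_0,f):f\in\mathcal F_{\max},\ \|f-f_0\|\ge\epsilon\}>0 .$$

*(iii) Suppose also that $\|f_0\|_{C^1}\le L$, and let $\mathcal O_0\subset\mathcal O$ be compact. There is $c=c(\mathcal O,\mathcal O_0,D,f_{\min},f_{\max},L)>0$ such that*
$$\mathsf S(f_0,f)\ge c\|f-f_0\|^2$$
*for all $f\in\mathcal F_{\max}$ with $f=f_0$ outside $\mathcal O_0$.*

In particular, $f_0$ is the only minimiser of $\Psi$, and the single function $\rho_{f_0}$ determines $f_0$. The competitors $f$ in (ii) and (iii) are merely measurable. For this reason the algorithm below needs no smoothness penalty.

## 3. Applications to statistical algorithms

### 3.1. Likelihood-based optimisation and sampling

As in [11], write $f_F=f_{\min}+e^F$. Let the prior $\Pi_n$ be a centred non-degenerate Gaussian measure on a $K_n$-dimensional subspace of $C(\bar{\mathcal O})$, with Cameron–Martin norm $\|\cdot\|_{\mathcal H_n}$. Assume $\sup_n\int\|F\|_\infty\,d\Pi_n<\infty$. For $d=2$ this covers the series priors of [11] with fixed truncation, and with arbitrary truncation if their regularity exceeds $2$.

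Up to a constant, the log-posterior density is
$$J_n(F)=\ell_n(f_F)-\tfrac12\|F\|_{\mathcal H_n}^2 .$$
The pCN algorithm with step size $\delta$ proposes $F'=\sqrt{1-2\delta}\,F+\sqrt{2\delta}\,\xi$, where $\xi\sim\Pi_n$. It accepts with probability $\min\{1,e^{\ell_n(f_{F'})-\ell_n(f_F)}\}$.

**Corollary 3.1.** *Let $\mathcal B$ be a basin from Theorem 2.2, with centre $f_{F_*}$ and constants $r,\Delta$. Let the starting point satisfy $\|F^{(0)}-F_*\|_\infty\le r$ and $\|F^{(0)}\|^2_{\mathcal H_n}=o(n)$. Almost surely, the following hold for all large $n$.*

*(a) If $J_n(F^{(k)})$ is non-decreasing and $\|F^{(k+1)}-F^{(k)}\|_\infty<r$ for all $k$, then $f_{F^{(k)}}\in\mathcal B$ for all $k$. The same is true along the gradient flow of $J_n$. Moreover, $J_n$ has a local maximum in $\mathcal B$.*

*(b) If $\delta=\delta_n\to0$ and $K_n\log(1/\delta_n)=o(n)$, the probability that pCN leaves $\mathcal B$ within $T$ steps is at most*
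$$T^2e^{-n\Delta}+CTe^{-c/\delta_n}.$$

*If $\Pi_n$ gives mass $e^{-o(n)}$ to every $\mathsf d$-neighbourhood of $f_0$, then the posterior probability of $\mathcal B$ tends to zero almost surely.*

With $\delta_n\asymp1/n$, which is roughly the tuning used in [11], the chain is trapped for $e^{cn}$ steps. For the series priors, $F^{(0)}$ can be a fixed finite series approximating $F_*$, and the conclusion holds at every higher truncation level allowed by the corollary. In Theorem 2.2(ii) with $c=f_{\min}+1$, one may take $F^{(0)}=0$. This is the cold start of [11].

### 3.2. Gradient descent on the convex contrast

Let $\hat\rho$ be an estimate of $\rho_{f_0}$, and let $[\,\cdot\,]$ denote clipping to $[f_{\min},f_{\max}]$. Projected gradient descent for $Z(f)+\int f\hat\rho$ on $\mathcal F_{\max}$ is the pointwise iteration
$$f^{(k+1)}=\big[f^{(k)}+\tau(\rho_{f^{(k)}}-\hat\rho)\big]. \tag{3.1}$$
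By (2.3), each step requires one eigenvalue problem, as does a likelihood evaluation in [11]. The data are not used again once $\hat\rho$ has been formed.

**Theorem 3.2.** *Let $d\ge1$, $D>0$ and $f_0\in\mathcal F_{\max}$.*

*(i) For every $\epsilon>0$ there are $\tau_0,\eta,T>0$ such that $\|f^{(k)}-f_0\|\le\epsilon$ for every $f^{(0)}\in\mathcal F_{\max}$, whenever $\tau\le\tau_0$, $k\tau\ge T$ and $\|\hat\rho-\rho_{f_0}\|_{L^1}\le\eta$.*

*(ii) In the setting of Theorem 2.3(iii), let $f^{(0)}\in\mathcal F_{\max}$ equal $f_0$ outside $\mathcal O_0$, and apply (3.1) on $\mathcal O_0$ only. There are $\tau_0,c,C>0$, depending on the quantities listed there, such that for all $\tau\le\tau_0$ and all $k$,*
$$\|f^{(k)}-f_0\|\le(1-c\tau)^k\|f^{(0)}-f_0\|+C\|\hat\rho-\rho_{f_0}\|_{L^2(\mathcal O_0)} .$$

### 3.3. Statistical guarantees

Fix an integer $s\ge1$. Let $\chi$ be a smooth kernel supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,s$. Put $\chi_b=b^{-d}\chi(\cdot/b)$. Let $\psi_1,\dots,\psi_N$ be an $L^2(\mathcal O)$-orthonormal basis of the polynomials of degree at most $\lceil b^{-1/2}\rceil$, so that $N\asymp b^{-d/2}$.

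Split the transitions into $I_1=\{1,\dots,\lfloor n/2\rfloor\}$ and $I_2=\{\lfloor n/2\rfloor+2,\dots,n\}$. For $\operatorname{dist}(x,\partial\mathcal O)>b$, define
$$\hat g^{(l)}_j(x)=\frac1{|I_l|}\sum_{i\in I_l}\nabla\chi_b(x-X_{(i-1)D})\,\psi_j(X_{iD}),\qquad \hat\rho(x)=\sum_{j=1}^N\hat g^{(1)}_j(x)\cdot\hat g^{(2)}_j(x).$$
Set $\hat\rho=0$ elsewhere.

**Theorem 3.3.** *Run (3.1) with this $\hat\rho$ from an arbitrary admissible starting point.*

*(i) Let $f_0\in\mathcal F_{\max}$ be arbitrary. If $b\to0$, $nb^{2+5d/4}\to\infty$, $\tau\to0$ and $k\tau\to\infty$, then $\|f^{(k)}-f_0\|\to0$ in probability.*

*(ii) In the setting of Theorem 3.2(ii), suppose $s\ge d/4$ and $\|f_0\|_{C^s(\bar{\mathcal O})}\le L$. Take $b=n^{-1/(2s+2+d)}$ and $\tau\le\tau_0$. Then, uniformly over such $f_0$,*
$$E\|f^{(k)}-f_0\|^2\le Cn^{-2s/(2s+2+d)}\qquad\text{for all }k\ge C\tau^{-1}\log n .$$

Part (i) covers discontinuous media and uses no knowledge near the boundary. The exponent in (ii) is that of [12] when $d=1$. It cannot be improved for $s>\max(2d-1,2+d/2)$: the hypotheses in the lower-bound proof of [1, Theorem 2.1] are bounded in $C^s$ and separated in $L^2$ by a multiple of $n^{-s/(2s+2+d)}$.

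## 4. Summary and further discussion

In the plane, local algorithms based on the likelihood do not converge globally, however fine the discretisation. In the same examples, and from the same starting points, the iteration (3.1) recovers the truth.

### 4.1. Scope of the obstruction

Theorem 2.2 is asymptotic. The constants $\Delta$ produced by the proof are small, and we make no claim about the particular conductivities simulated in [11]. Whether the constant start can be trapped on a convex domain remains open. Corollary 3.1 does not cover the unadjusted Langevin algorithm.

The cases $d=1$ and $d\ge3$ are also open. For $d\ge3$, thin conducting fibres can connect distant regions while barely affecting the material they cross [5], so our argument does not extend.

### 4.2. Scope of the convex method

Theorem 3.3 counts exact evaluations of $\rho_f$, and we have not analysed finite element errors. It gives rates but no efficiency or uncertainty quantification. Theorem 2.3(i) uses only the linearity of $f\mapsto\mathcal E_f$, so it also holds for matrix-valued conductivities.

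## 5. Proofs of Theorems 2.3, 3.2, 3.3 and Corollary 3.1

We use the auxiliary estimates of Appendix B. Write $A_0,R_0,p_0,\rho_0$ for the objects associated with $f_0$, and put $h=f-f_0$.

### 5.1. Proof of Theorem 2.3

**Step 1: Convexity.** Let $G(\lambda)=e^{-2D\lambda}/(2D)$ and $m_{jk}=\langle e_{g,j},e_{f,k}\rangle^2$. The rows and columns of $(m_{jk})$ sum to one, and $\sum_km_{jk}\lambda_{f,k}=\mathcal E_f(e_{g,j},e_{g,j})$. Therefore
$$\mathsf S(g,f)=\sum_{j,k}m_{jk}\Big\{G(\lambda_{f,k})-G(\lambda_{g,j})-G'(\lambda_{g,j})(\lambda_{f,k}-\lambda_{g,j})\Big\}. \tag{5.1}$$
All sums converge absolutely because $f/g$ is bounded. Each bracket is non-negative since $G$ is convex. This proves (i).

**Step 2: A lower bound.** Take $g=f_0$, write $(\lambda_j,e_j)$ for its eigenpairs, and put $\mathsf S=\mathsf S(f_0,f)$. For $\lambda_j\le\Lambda$, the bracket in (5.1) is at least
$$c_\Lambda\frac{(\lambda_{f,k}-\lambda_j)^2}{1+\lambda_{f,k}} .$$
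Indeed, $G$ is strongly convex on bounded intervals, and the bracket grows linearly in $\lambda_{f,k}$. Also
$$(\lambda_{f,k}-\lambda_j)\langle e_j,e_{f,k}\rangle=\int h\nabla e_j\cdot\nabla e_{f,k}.$$
Let $E_\Lambda=\operatorname{span}\{e_j:\lambda_j\le\Lambda\}$. Expand $u\in E_\Lambda$ in the $e_j$ and $v\in H^1$ in the $e_{f,k}$. The Cauchy–Schwarz inequality and $f\le f_{\max}$ give
$$\Big|\int h\nabla u\cdot\nabla v\Big|\le C_\Lambda\sqrt{\mathsf S}\,\|u\|\,\|v\|_{H^1}. \tag{5.2}$$

Let $V$ be the gradient of the Newton potential of $h1_{\mathcal O}$. Then $\nabla\cdot V=h$ and $\|V\|_{H^1(\mathcal O)}\le C\|h\|$, so
$$\|h\|^2=\sum_{i=1}^d\int h\nabla x_i\cdot\nabla V_i .$$
Replace $x_i$ by any $u_i\in E_\Lambda$ and apply (5.2). This yields
$$\|h\|\le C\sum_{i=1}^d\Big(C_\Lambda\|u_i\|\sqrt{\mathsf S}+\|h\nabla(u_i-x_i)\|\Big), \tag{5.3}$$
where $C$ depends only on $\mathcal O$.

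**Step 3: Part (ii).** The spectral projections of $x_i$ onto $E_\Lambda$ converge to $x_i$ in $H^1$, and $|h|\le f_{\max}$. For large $\Lambda$, the last terms in (5.3) therefore contribute at most $\epsilon/2$. If $\|h\|\ge\epsilon$, this bounds $\mathsf S$ from below.

**Step 4: Part (iii).** Choose $\varphi_i\in C_c^\infty(\mathcal O)$ equal to $x_i$ near $\mathcal O_0$. Then $\|(1+A_0)\varphi_i\|_\infty\le C$. Put
$$u_i=1_{[0,\Lambda]}(A_0)P_{t,f_0}\varphi_i .$$
By the spectral theorem, $\|u_i\|\le C$ and $\|u_i-\varphi_i\|\le C(t+\Lambda^{-1})$.

The operator $P_{t,f_0}$ is a contraction on $L^\infty$. By Lemma B.1(a), the kernel of $1_{(\Lambda,\infty)}(A_0)P_{t,f_0}$ is bounded by $C_te^{-\Lambda t/2}$. Hence $\|(1+A_0)(u_i-\varphi_i)\|_\infty\le C$ once $\Lambda\ge\Lambda(t)$.

By (B.2), $u_i-\varphi_i$ is then bounded in $C^{1,1/2}$ on a neighbourhood of $\mathcal O_0$, with a bound independent of $t$ and $\Lambda$. Interpolation shows that $\sup_{\mathcal O_0}|\nabla(u_i-x_i)|$ is arbitrarily small for small $t$ and large $\Lambda$. Since $h$ vanishes outside $\mathcal O_0$, the last terms in (5.3) can be absorbed into the left side. $\square$

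### 5.2. Proof of Theorem 3.2

**Step 1: One iteration.** Put $M=f_{\max}$, $\Gamma=\rho_f-\rho_0$ and $f^+=[f+\tau\Gamma]$. Theorem 2.3(i) gives
$$\int h\Gamma=-\mathsf S(f_0,f)-\mathsf S(f,f_0)\le-\mathsf S(f_0,f). \tag{5.4}$$
For every $a\in[1,2]$ we have the pointwise inequality
$$(f^+-f_0)^2\le h^2+2\tau h\Gamma+3M^{2-a}|\tau\Gamma|^a. \tag{5.5}$$
If $|\tau\Gamma|\le M$, this follows from $|f^+-f_0|\le|h+\tau\Gamma|$. Otherwise, the left side is at most $M|\tau\Gamma|$, and $|2\tau h\Gamma|\le2M|\tau\Gamma|$.

Let $\phi^f_y=(1+A_f)p_f(\cdot,y)$. By Lemma B.1(a), $\|\phi^f_y\|_\infty\le C$ uniformly in $f$ and $y$. Let $q\in(1,2]$ be the exponent in (B.1).

**Step 2: Part (i).** Since $p_f(\cdot,y)=R_f\phi^f_y$, estimate (B.1) and Jensen's inequality give $\int\rho_f^q\le C$ on $\mathcal F_{\max}$. Replacing $\rho_0$ by $\hat\rho$ changes $(f^+-f_0)^2$ by at most $2M\tau|\hat\rho-\rho_0|$. With $h_k=f^{(k)}-f_0$, (5.4) and (5.5) therefore give
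$$\|h_{k+1}\|^2\le\|h_k\|^2-2\tau\,\mathsf S(f_0,f^{(k)})+C\tau^q+2M\tau\eta .$$
By Theorem 2.3(ii), there is $s_0>0$ such that $\mathsf S(f_0,f)\ge s_0$ whenever $\|h\|\ge\epsilon/2$. Choose $\tau_0$ and $\eta$ with $C\tau_0^{q-1}+2M\eta\le s_0$ and $\tau_0s_0\le\epsilon^2/2$.

If $\|h_k\|\ge\epsilon/2$, the squared error decreases by at least $\tau s_0$. Otherwise $\|h_{k+1}\|\le\epsilon$. This proves (i) with $T=M^2/s_0$.

**Step 3: Bounds on $\Gamma$ for part (ii).** For bounded $\phi$, the function $w=(R_f-R_0)\phi$ satisfies
$$\int wv+\mathcal E_f(w,v)=-\int h\nabla R_0\phi\cdot\nabla v,\qquad v\in H^1 .$$
On $\mathcal O_0$ we have $|\nabla R_0\phi|\le C\|\phi\|_\infty$ by (B.2). The energy estimate and (B.1) thus give
$$\|(R_f-R_0)\phi\|_{W^{1,p}}\le C\|h\|_{L^p}\|\phi\|_\infty,\qquad p\in\{2,2q\}. \tag{5.6}$$
Apply this with $p=2$ to the kernels at time $D/2$. Lemma B.1(b) then shows that
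$$\int\|\phi^f_y-\phi^{f_0}_y\|^2\,dy\le C\|h\|^2 .$$
Put $w_y=(R_f-R_0)\phi^f_y$. Then $(p_f-p_0)(\cdot,y)=w_y+R_0(\phi^f_y-\phi^{f_0}_y)$, and so
$$\|\sqrt{\rho_f}-\sqrt{\rho_0}\|\le\|\nabla_x(p_f-p_0)\|\le C\|h\|. \tag{5.7}$$

Next, $p_f(\cdot,y)=R_0\phi^f_y+w_y$. Hence there is a constant $\bar\rho$ such that, on $\mathcal O_0$,
$$\rho_0\le\bar\rho,\qquad \rho_f\le\bar\rho/2+2\int|\nabla w_y|^2\,dy .$$
Where $\rho_f>\bar\rho$, this implies $|\Gamma|\le\rho_f\le4\int|\nabla w_y|^2dy$. By (5.6) and (5.7),
$$\int_{\mathcal O_0\cap\{\rho_f>\bar\rho\}}|\Gamma|^q\le C\int|h|^{2q}\le C\|h\|^2,\qquad \int_{\mathcal O_0\cap\{\rho_f\le\bar\rho\}}\Gamma^2\le C\|h\|^2 .$$

**Step 4: Contraction.** Use (5.5) with $a=q$ on the first of these sets and with $a=2$ on the second. With (5.4) and Theorem 2.3(iii), we obtain
$$\|f^+-f_0\|^2_{L^2(\mathcal O_0)}\le(1-2c\tau+C\tau^q+C\tau^2)\|h\|^2 .$$
Since $q>1$, the factor is at most $1-c\tau$ for small $\tau$. Clipping is $1$-Lipschitz, so
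$$\|h_{k+1}\|\le(1-c\tau/2)\|h_k\|+\tau\|\hat\rho-\rho_0\|_{L^2(\mathcal O_0)} .$$
Iterating proves (ii). $\square$

### 5.3. Proof of Theorem 3.3

Regard $g(x)=\nabla_xp_0(x,\cdot)$ and $\hat g^{(l)}(x)=\sum_j\hat g^{(l)}_j(x)\psi_j$ as elements of $L^2(\mathcal O;\mathbb R^d)$. Then $\rho_0(x)=\|g(x)\|^2$. Let $\pi_N$ be the projection onto the span of the $\psi_j$. For $\operatorname{dist}(x,\partial\mathcal O)>b$,
$$\bar g(x):=E\hat g^{(l)}(x)=(\chi_b*\pi_Ng)(x).$$
Put $\varepsilon^{(l)}=\hat g^{(l)}-\bar g$ and $\sigma^2=(nb^{d+2})^{-1}$.

**Variance.** The chain has a uniform spectral gap. Hence an average of $n'$ consecutive values $\Phi(X_{(i-1)D},X_{iD})$ has variance at most $(C/n')\iint\Phi^2p_0$. Since $p_0\le C$,
$$E\langle\varepsilon^{(l)}(x),v\rangle^2\le C\sigma^2\|v\|^2,\qquad E\|\varepsilon^{(l)}(x)\|^2\le CN\sigma^2 .$$
The joint law of the two blocks of data has density at most $\sup p_0$ with respect to the product of their laws. Therefore $E\langle\varepsilon^{(1)}(x),\varepsilon^{(2)}(x)\rangle^2\le CN\sigma^4$, and
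$$E\big(\hat\rho(x)-\|\bar g(x)\|^2\big)^2\le C\sigma^2\|\bar g(x)\|^2+CN\sigma^4 . \tag{5.8}$$

**Part (i).** The function $\bar g$, extended by zero, converges to $g$ in $L^2(\mathcal O^2)$. Moreover $\sqrt N\sigma^2\to0$. By (5.8), $E\|\hat\rho-\rho_0\|_{L^1}\to0$, and Theorem 3.2(i) applies.

**Part (ii).** Elliptic regularity shows that $P_{D/2,f_0}$ maps $L^2$ boundedly into $H^{s+1}$. In particular $\sup_y\|p_0(\cdot,y)\|_{H^{s+1}}\le C$.

We also have $g(x)=P_{D/2,f_0}[\nabla_xp_{D/2,f_0}(x,\cdot)]$. By (B.2), $\|g(x)\|_{H^{s+1}}\le C$ for $x$ in a neighbourhood of $\mathcal O_0$. The standard polynomial and kernel approximation bounds give
$$\sup_{x\in\mathcal O_0}\big(\|g(x)\|^2-\|\pi_Ng(x)\|^2\big)\le Cb^{s+1},\qquad \int_{\mathcal O_0}\|\bar g(x)-\pi_Ng(x)\|^2dx\le Cb^{2s}.$$
With the stated bandwidth, $\sigma^2=b^{2s}$ and $N\sigma^2\le Cb^{2s-d/2}\le C$. Together with (5.8), these bounds yield $E\|\hat\rho-\rho_0\|^2_{L^2(\mathcal O_0)}\le Cb^{2s}$. Theorem 3.2(ii) completes the proof. $\square$

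### 5.4. Proof of Corollary 3.1

We have $\mathsf d(f_F,f_{F'})\le\|F-F'\|_\infty$. A sequence with increments smaller than $r$, or a continuous path, can therefore leave $\mathcal B$ only through the rim.

**(a)** On the rim, $J_n\le\ell_n(f_0)-3n\Delta<J_n(F^{(0)})$. This proves the trapping statements. It also shows that the bounded set $\{F:f_F\in\mathcal B,\ J_n(F)\ge J_n(F^{(0)})\}$ is closed. A maximiser of $J_n$ on this set is a local maximum, since $\mathcal B$ is open.

**(b)** By Gaussian concentration, outside an event of probability $CTe^{-c/\delta}$, all prior draws satisfy $\|\xi\|_\infty\le r/(5\sqrt\delta)$. Since $\delta\le1-\sqrt{1-2\delta}\le2\delta$, induction then gives $\|F^{(k)}\|_\infty\le\sqrt2r/(5\delta)$ for small $\delta$. Every increment is thus at most $3\sqrt2r/5<r$.

It remains to bound the probability of visiting the rim. The proposal from $F^{(0)}$ has density at most
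$$(2\delta)^{-K_n/2}\exp\big(\tfrac12\|F^{(0)}\|_{\mathcal H_n}^2\big)=e^{o(n)}$$
with respect to $\Pi_n$. The sub-probability law of an accepted move from $F^{(0)}$ is therefore dominated by
$$e^{o(n)}\,e^{\ell_n(f_F)-\ell_n(f_{F^{(0)}})}\,\Pi_n(dF).$$
This measure is invariant for pCN. By (2.1) and (2.2), it gives the rim mass at most $e^{o(n)-2n\Delta}$. Summing over the time of the first acceptance and the time of the visit gives $T^2e^{-n\Delta}$.

Finally, Lemma B.3 gives $\sup_{\mathcal B}\ell_n\le\ell_n(f_0)-cn$ for some $c>0$. It also gives $\ell_n\ge\ell_n(f_0)-cn/2$ on a small neighbourhood of $f_0$. The last claim follows from Bayes' formula. $\square$

## Appendix A. Proof of Theorem 2.2

### A.1. Proof strategy

Throughout, $d=2$. We attach an integer vector $\kappa(f)$ to the nodal domains of $e_f:=e_{f,1}$ and show that it is locally constant (Section A.2). An energy bound shows that $\kappa(f)$ is defined whenever $p_f$ is within an explicit distance of $p_{f_0}$ (Section A.3). We then construct conductivities whose kernels are much closer than this distance but whose invariants differ (Sections A.4 and A.5).

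### A.2. A nodal invariant

Fix pairwise disjoint closed axis-parallel rectangles $Q_0^\pm,\dots,Q_m^\pm\subset\bar{\mathcal O}$, which we call *cores*. For each $i\ge1$, fix a simply connected open set $N_i\subset\mathbb R^2$ that contains $Q_0^+\cup Q_i^+$ and misses $Q_0^-\cup Q_i^-$.

A horizontal or vertical segment joining opposite sides of $Q_i^\pm$ is *good* if $\pm e_f>0$ on it. Let $\mathcal W$ be the set of $f\in\mathcal F$ such that $\lambda_{f,1}<\lambda_{f,2}$ and, for some choice of the sign of $e_f$, every core contains a good horizontal and a good vertical segment. Such segments intersect. Hence this choice of sign is unique, and the good segments of each core have a path-connected union.

For $f\in\mathcal W$, the sets $\{e_f>0\}$ and $\{e_f<0\}$ are path-connected. This is Courant's argument: the restrictions of $e_f$ to three nodal domains would span a three-dimensional space with Rayleigh quotient $\lambda_{f,1}$, forcing $\lambda_{f,2}\le\lambda_{f,1}$.

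Choose points $z_i^\pm$ on good segments of $Q_i^\pm$. For $i\ge1$, join $z_0^+$ to $z_i^+$ by a path in $\{e_f>0\}$, and return to $z_0^+$ by a path in $N_i$. Call the resulting loop $\gamma_i$, and define
$$\kappa_i(f)=\operatorname{wind}(\gamma_i,z_i^-)-\operatorname{wind}(\gamma_i,z_0^-).$$

**Lemma A.1.** *The vector $\kappa(f)$ does not depend on these choices. If $f\in\mathcal W$ and $\|p_g-p_f\|$ is small enough, then $g\in\mathcal W$ and $\kappa(g)=\kappa(f)$.*

*Proof.* A loop in $\{e_f>0\}$ winds equally often around $z_i^-$ and $z_0^-$, because these points are joined in $\{e_f<0\}$. A loop in $N_i$ winds around neither. So the choice of paths is irrelevant.

The points $z^-$ can be moved along good segments without meeting $\gamma_i$. The points $z^+$ can be moved along good segments, which lie in both $\{e_f>0\}$ and $N_i$. So the choice of points is irrelevant.

If $\|p_g-p_f\|\to0$, then $p_g\to p_f$ uniformly by Lemma B.2. Since $\lambda_{f,1}$ is simple, $e_g\to e_f$ uniformly for a suitable choice of signs. The finitely many segments and paths used for $f$ then also serve for $g$. $\square$

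Good segments will be found from the following elementary fact. If $u\in H^1(Q)$ is continuous on a rectangle $Q$, then some horizontal and some vertical segment across $Q$ satisfy
$$\sup u^2\le C_Q\int_Q\big(u^2+|u||\nabla u|\big). \tag{A.1}$$
To see this, apply the fundamental theorem of calculus to $u^2$ on each segment and average over segments.

### A.3. From the invariant to a basin

Put
$$\mu=e^{-D\lambda_{f_0,1}},\qquad \zeta=\Big(1+\frac{\lambda_{f_0,1}+1/D}{f_{\min}}\Big)^{-1/2}.$$

**Proposition A.2.** *Given $\alpha,C_0>0$ and bounds above and below on the side lengths of the cores, there is $\eta>0$ with the following property. Suppose that:*

1. *$p_f\le C_0$ for all $f\in\mathcal F$, and $p_{f_0},p_{f_*}\ge1/2$;*
2. *$e^{-D\lambda_{f_0,2}}\le\mu/2$, and $\|e_{f_0}-\alpha_i^\pm\|_{L^2(Q_i^\pm)}\le\eta\zeta$ for constants with $\pm\alpha_i^\pm\ge\alpha$;*
3. *$\|p_{f_*}-p_{f_0}\|\le\eta\mu\zeta$.*

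*Then $f_0,f_*\in\mathcal W$. If $\kappa(f_*)\ne\kappa(f_0)$, then $f_*$ is the centre of a spurious basin on which $\kappa$ is constant. The basin remains spurious for all truths near $f_0$.*

*Proof.* Let $\epsilon=c_0\mu\zeta$, with $c_0\le1/20$ to be chosen, and let $\mathcal U=\{f:\|p_f-p_{f_0}\|<2\epsilon\}$.

For $f\in\mathcal U$, Weyl's inequality gives $e^{-D\lambda_{f,1}}\ge0.9\mu$ and $e^{-D\lambda_{f,2}}\le0.6\mu$. Thus $\lambda_{f,1}$ is simple, and
$$\|\nabla e_f\|^2\le\lambda_{f,1}/f_{\min}\le\zeta^{-2}.$$
The Davis–Kahan inequality gives $\|e_f-e_{f_0}\|\le Cc_0\zeta$ for a suitable sign. For $u=e_f-\alpha_i^\pm$, the right side of (A.1) is therefore at most $C(c_0+\eta)$. Fix $c_0$ so that this is less than $\alpha^2$ for all $\eta\le c_0/2$. Then $\mathcal U\subset\mathcal W$.

Define
$$\mathcal B=\{f:\|p_f-p_{f_0}\|<\epsilon,\ \kappa(f)=\kappa(f_*)\}.$$
By Lemmas A.1 and B.1(c), this set is open, contains $f_*$, and satisfies $\inf_{\mathcal B}\|p_f-p_{f_0}\|>0$.

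Let $f\in\mathcal B$ and $\mathsf d(f,g)<r$. For small $r$, independent of $f$, Lemma B.1(c) shows that the path $f^{1-t}g^t$, $0\le t\le1$, stays in $\mathcal U$. Hence $\kappa(g)=\kappa(f_*)$. It follows that every $g$ in the rim satisfies $\|p_g-p_{f_0}\|\ge\epsilon$.

Put $\Delta=\epsilon^2/(16C_0)$. By Lemma B.3, uniformly on the rim,
$$n^{-1}(\ell_n(g)-\ell_n(f_0))\le-4\Delta+o(1).$$
Now shrink $r$ so that the ball $\{\mathsf d(f,f_*)\le r\}$ lies in $\mathcal B$, and so that $p_f\ge1/4$ and $\|p_f-p_{f_0}\|\le2\eta\mu\zeta$ on it. Lemma B.3 gives, uniformly on this ball,
$$n^{-1}(\ell_n(f)-\ell_n(f_0))\ge-16\eta^2\mu^2\zeta^2-o(1).$$
For small $\eta$, the right side is at least $-\Delta/2-o(1)$. This proves (2.1) and (2.2). Both bounds have slack, so the same argument applies to nearby truths. $\square$

### A.4. Proof of part (i)

Here $\mathcal O,D,f_{\min}$ and $m$ are fixed. We let a wall thickness $w$ tend to zero, and constants do not depend on $w$.

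**Step 1: Geometry.** Take a closed axis-parallel rectangle $Y_0\subset\mathcal O$. Take small disjoint closed axis-parallel squares $Y_1,\dots,Y_m\subset\mathcal O$, centred on its top edge and away from its other edges. Let $U$ be the interior of the symmetric difference $Y_0\triangle(Y_1\cup\dots\cup Y_m)$.

The components of $U$ are the notched rectangle $G_0^+$ and the upper halves $G_i^+$ of the squares. The components of $\mathcal O\setminus\bar U$ are the outer region $G_0^-$ and the lower halves $G_i^-$. Choose a core $Q_i^\pm$ inside each $G_i^\pm$.

The boundary of $Y_i$ crosses that of $Y_0$ at two points. At each of them, $G_0^+$ and $G_i^+$ occupy two opposite quadrants, while $G_0^-$ and $G_i^-$ occupy the other two.

For $\omega\in\{\text{left},\text{right}\}^m$, modify $U$ as follows. For each $i$, add a square of side $20w$ centred at the crossing named by $\omega_i$, and remove such a square at the other crossing. Call the result $U^\omega$. Let $\operatorname{sd}$ be the signed $\ell^\infty$-distance to $\partial U^\omega$, positive in $U^\omega$. Define
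$$\Omega^\omega_\pm=\{\pm\operatorname{sd}>w\},\qquad u^\omega=\max\{-1,\min\{1,\operatorname{sd}/w\}\}.$$
Both sets $\Omega_\pm^\omega$ are connected. We call $\{|\operatorname{sd}|\le w\}$ the *wall*.

Outside $O(1)$ squares of side $O(w)$, the wall consists of straight strips. These strips do not depend on $\omega$, and $u^\omega$ is linear across them. With $\ell$ the perimeter of $U$, it follows that
$$\|u^\omega-u^{\omega'}\|\le Cw,\qquad \|\nabla u^\omega\|^2=2\ell/w+O(1). \tag{A.2}$$

**Step 2: A constrained eigenvalue problem.** Let $\mathcal V$ be the space of $H^1$ functions that are constant on each of $\Omega_\pm^\omega$. Let $\mathcal V_0$ be the subspace vanishing on both. For $v\in\mathcal V_0$,
$$\|v\|\le Cw\|\nabla v\|,\qquad \Big|\int\nabla u^\omega\cdot\nabla v\Big|\le C\|\nabla v\|. \tag{A.3}$$
The first bound is Poincaré's inequality on squares of side $100w$, on at least half of each of which $v$ vanishes. For the second, each straight strip contributes zero, since $v$ vanishes on both its sides. On the remaining squares, $\nabla u^\omega$ has bounded $L^2$ norm.

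Let $0=\beta_0<\beta_1^\omega\le\beta_2^\omega$ be the first eigenvalues of $\int|\nabla v|^2$ on $\mathcal V$. Testing with $u^\omega$ gives $\beta_1^\omega\le C/w$. Since $\mathcal V_0$ has codimension two, (A.3) gives $\beta_2^\omega\ge c/w^2$.

Write the normalised eigenfunction for $\beta_1^\omega$ as
$$e^\omega=a_0+a_1u^\omega+v,\qquad v\in\mathcal V_0,\ a_1\ge0 .$$
The coefficients are bounded because $\|e^\omega\|=1$. Testing the eigenvalue equation with $v$ and using (A.3),
$$\|\nabla v\|^2=\beta_1^\omega\langle e^\omega,v\rangle-a_1\int\nabla u^\omega\cdot\nabla v\le C\|\nabla v\| .$$
Hence $\|\nabla v\|\le C$ and $\|v\|\le Cw$. So $e^\omega$ is within $O(w)$ in $L^2$ of the centred and normalised version of $u^\omega$. By (A.2),
$$\|e^\omega-e^{\omega'}\|\le Cw,\qquad w\beta_1^\omega\to\bar\beta>0, \tag{A.4}$$
with $\bar\beta$ independent of $\omega$. Also $\pm e^\omega\ge\alpha$ on $\Omega_\pm^\omega$, for a fixed $\alpha>0$.

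**Step 3: Smooth conductivities.** Choose smooth functions $\psi^\omega:\bar{\mathcal O}\to[0,1]$ that vanish exactly on the wall and equal one near $\partial\mathcal O$. Fix $\omega_0$, and put
$$f^\omega=c^\omega(1-\psi^\omega)+k\psi^\omega,\qquad c^\omega=2f_{\min}\,\beta_1^{\omega_0}/\beta_1^\omega,\qquad f_0=f^{\omega_0}.$$
By (A.4), $c^\omega\to2f_{\min}$ as $w\to0$.

Let $k\to\infty$ with $w$ fixed. On $\mathcal V$, the form $\mathcal E_{f^\omega}$ equals $c^\omega\int|\nabla v|^2$. Normalised sequences of bounded energy are precompact in $L^2$, and their limits lie in $\mathcal V$. By the min–max principle and lower semicontinuity, $\lambda_{f^\omega,j}\to c^\omega\beta_j^\omega$ for $j=1,2$, and $e_{f^\omega}\to e^\omega$ in $L^2$. The last convergence is uniform by Lemma B.2. By the choice of $c^\omega$, the limiting first eigenvalue is the same for all $\omega$.

Fix $k=k(w)$ large enough. Then $\mu\ge e^{-C/w}$, $\zeta\asymp\sqrt w$, and $|e^{-D\lambda_{f^\omega,1}}-\mu|\le\mu w$. The terms with $j\ge2$ in the spectral expansion of $p_{f^\omega}$ have total $L^2$ norm at most
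$$Ce^{-D\lambda_{f^\omega,2}/2}\le Ce^{-c/w^2}\le\mu w .$$
With (A.4), this gives
$$\|p_{f^\omega}-p_{f_0}\|\le C\mu w\le C'\sqrt w\,\mu\zeta .$$
Moreover, $\|p_{f^\omega}-1\|_\infty\to0$ as $w\to0$, by Lemma B.1(a). The hypotheses of Proposition A.2 therefore hold for small $w$.

**Step 4: The invariants.** We have $e_{f^\omega}>0$ on $\Omega^\omega_+$. So the positive path defining $\kappa_i$ can be taken through $G_0^+$, then the crossing $\omega_i$, then $G_i^+$. The left and right routes differ by a loop that winds once around $G_i^-$ and not around $Q_0^-$.

Thus $\kappa_i(f^\omega)$ depends only on $\omega_i$ and takes two different values. Proposition A.2 yields $2^m-1\ge m$ disjoint spurious basins. $\square$

### A.5. Proof of part (ii)

**Step 1: A ladder.** Choose $\theta>1$ with $2\log\theta<\epsilon$ and $c/\theta^2>f_{\min}$. Take four rooms
$$G_l=(-1,1)\times(2l,2l+1),\qquad l=1,\dots,4,$$
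called positive for odd $l$ and negative for even $l$. Take a positive and a negative rail,
$$J_\pm=\{2<\pm x_1<2+a,\ 2<x_2<9\}.$$
Join each room to each rail by a horizontal tube of length one at the mid-height of the room. The tube has width $\theta t$ if the signs of room and rail agree, and width $t$ otherwise.

Let $f_*\equiv c$. Let $f_0$ be a smooth function with values in $[c/\theta,c\theta]$, equal to $c/\theta$ near the wide tubes and to $c\theta$ near the narrow tubes.

**Step 2: The limiting network.** As $t\to0$, the quantities $\lambda_{f,j}/t$ for $j\le5$ converge to the eigenvalues of a six-node network. Its masses are the areas of the rooms and rails. Its conductances are the products of conductivity and width of the tubes, divided by $t$. Eigenfunctions for simple eigenvalues converge in $L^2$ to the corresponding eigenvectors.

This is the classical thin-channel limit (see [14]); we recall the argument. Functions that are constant on the six pieces and linear along the tubes give the upper bounds. Conversely, a normalised function of energy $O(t)$ is within $O(\sqrt t)$ of a constant in $H^1$ on each piece. By the trace embedding into $L^4$, its averages over the tube mouths are within $O(t^{1/4})$ of these constants. Cauchy–Schwarz along the tubes gives the matching lower bound for the energy, and the mass in the tubes tends to zero.

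For $f_*$, let $a\to0$ in this network. The first three non-zero eigenvalues converge to $c/2$ times
$$\frac{4\theta}{1+\theta},\qquad 1+\theta,\qquad 1+\theta,$$
and the other two diverge. The first is simple because $\theta>1$. Up to normalisation, its limiting eigenvector equals $\pm1$ on the rooms according to their signs, and $\pm(\theta-1)/(\theta+1)$ on $J_\pm$.

The network for $f_0$ is the mirror image of that for $f_*$. It has the same eigenvalues, and its first eigenvector has the same values on the rooms. The values on the two rails are exchanged. Hence
$$\|e_{f_*}-e_{f_0}\|\le C\sqrt a+o(1),\qquad \lambda_{f_*,1}/\lambda_{f_0,1}\to1\qquad(t\to0).$$

**Step 3: Choice of parameters.** Fix $a$ small, and then $t$ small. Round off the corners on a much smaller scale; the eigenpairs are continuous under this uniformly Lipschitz perturbation. Dilate to unit area, by a factor bounded above and below. Multiply $f_0$ by a constant close to one so that $\lambda_{f_0,1}=\lambda_{f_*,1}$ exactly. Then $f_0>f_{\min}$ and $\mathsf d(f_0,c)<\epsilon$.

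As cores $Q_0^+,Q_1^-,Q_1^+,Q_0^-$, take the parts $|x_1|\le1/2$ of $\bar G_1,\dots,\bar G_4$, in this order. For $D\ge1$, $\zeta$ is bounded below uniformly in the small parameters.

As $D\to\infty$, we have $p_f\to1$ uniformly over $\mathcal F$ by Lemma B.1(a), and $e^{-D\lambda_{f_0,2}}/\mu\to0$. Also
$$\limsup_{D\to\infty}\mu^{-1}\|p_{f_*}-p_{f_0}\|\le2\|e_{f_*}-e_{f_0}\| .$$
So the hypotheses of Proposition A.2 hold for all large $D$.

**Step 4: The invariants.** By (A.1), $e_{f_*}$ is negative on a vertical segment across $G_2$ and on one across $G_4$. It is also negative on a horizontal segment across $J_-$ between the heights of $G_1$ and $G_2$.

Removing these three cuts leaves a simply connected domain. Every positive path from $Q_0^+$ to $Q_1^+$ is therefore homotopic, in the complement of the cuts, to the route along $J_+$. We may take the points $z_i^-$ on the cuts, so this route computes $\kappa_1(f_*)$.

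In the same way, the route along $J_-$ computes $\kappa_1(f_0)$. The two routes form a loop that winds once around $G_2$ and not around $G_4$. Hence $\kappa(f_*)\ne\kappa(f_0)$, and Proposition A.2 applies. $\square$

## Appendix B. Auxiliary results on elliptic equations and heat kernels

### B.1. Elliptic estimates

We use two published results. The first is Meyers' estimate in its Neumann form [13, Theorem 1]. There are $q\in(1,2]$ and $C$, depending only on $\mathcal O,f_{\min},f_{\max}$, with the following property. If $f\in\mathcal F_{\max}$ and $w\in H^1$ satisfies
$$\int wv+\mathcal E_f(w,v)=\int\phi v+\int\Phi\cdot\nabla v\qquad\text{for all }v\in H^1,$$
then
$$\|w\|_{W^{1,2q}}\le C(\|\phi\|_{L^{2q}}+\|\Phi\|_{L^{2q}}). \tag{B.1}$$

The second is the interior Schauder estimate [10, Theorem 8.32 and Corollary 8.36], combined with $\|R_{f_0}\phi\|_\infty\le\|\phi\|_\infty$. If $\|f_0\|_{C^1}\le L$ and $\mathcal O_1\Subset\mathcal O$, then
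$$\|R_{f_0}\phi\|_{C^{1,1/2}(\mathcal O_1)}\le C\|\phi\|_\infty. \tag{B.2}$$

### B.2. Estimates for the Neumann heat kernel

In this section, constants depend only on $\mathcal O$, $f_{\min}$ and the time parameters. No upper bound on $f$ is used.

**Lemma B.1.** *Let $f,g\in\mathcal F$.*

*(a) We have $\lambda_{f,1}\ge c$. For bounded Borel $\varphi$, the kernel of $\varphi(A_f)P_{t,f}$ is bounded by $C_t\sup|\varphi|$. In particular, $p_f$ and $A_fp_f(\cdot,y)$ are uniformly bounded, and $\|p_f-1\|_\infty\le C_te^{-(D-t)\lambda_{f,1}}$ for $t\le D$.*

*(b) For $\varphi(\lambda)=e^{-D\lambda}$ and $\varphi(\lambda)=(1+\lambda)e^{-D\lambda}$,*
$$\|\varphi(A_f)-\varphi(A_g)\|_{HS}^2\le C\int\Big(\|(R_f-R_g)p_{D/2,f}(\cdot,y)\|^2+\|(R_f-R_g)p_{D/2,g}(\cdot,y)\|^2\Big)dy .$$

*(c) $\|p_f-p_g\|\le C\,\mathsf d(f,g)$.*

*Proof.* (a) Since $\mathcal E_f(u,u)\ge f_{\min}\|\nabla u\|^2$, the Poincaré and Nash inequalities hold uniformly in $f$. They give the spectral gap and the bound $p_{t,f}\le C_t$ [9, Section 2.4]. The kernel in question equals $\langle p_{t/2,f}(x,\cdot),\varphi(A_f)p_{t/2,f}(y,\cdot)\rangle$, and $\|p_{t/2,f}(x,\cdot)\|^2=p_{t,f}(x,x)$.

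(b) The mean value theorem in the variable $1/(1+\lambda)$ gives
$$|\varphi(\lambda)-\varphi(\lambda')|\le C\big(e^{-D\lambda/2}+e^{-D\lambda'/2}\big)\Big|\frac1{1+\lambda}-\frac1{1+\lambda'}\Big| .$$
Take $\lambda=\lambda_{f,k}$ and $\lambda'=\lambda_{g,j}$, square, multiply by $\langle e_{f,k},e_{g,j}\rangle^2$, and sum over $j,k$.

(c) With $t=\mathsf d(f,g)$, comparison of the forms gives $e^{-t}R_f\le R_g\le e^tR_f$. Hence $\|R_f-R_g\|_{L^2\to L^2}\le e^t-1$. Apply (b) when $t\le1$, and (a) otherwise. $\square$

The next lemma is Lebesgue's oscillation argument; see [4] for its use with unbounded planar conductivities.

**Lemma B.2.** *If $d=2$, the family $\{p_f:f\in\mathcal F\}$ is equicontinuous on $\bar{\mathcal O}^2$.*

*Proof.* Let $u=p_f(\cdot,y)$. By Lemma B.1(a), $\|\nabla u\|\le C$ and $\|A_fu\|_\infty\le C$. Fix $x\in\bar{\mathcal O}$. For small $r$, the set $\sigma_r=\partial B(x,r)\cap\mathcal O$ is connected, and for almost every such $r$,
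$$(\operatorname{osc}_{\sigma_r}u)^2\le2\pi r\int_{\sigma_r}|\nabla u|^2 .$$
Integrate against $dr/r$ over $(\varrho,\sqrt\varrho)$. This yields some $r$ in that interval with $\operatorname{osc}_{\sigma_r}u\le C|\log\varrho|^{-1/2}$.

For $k\ge k_0=\sup_{\sigma_r}u$, the function $v_k=(u-k)_+1_{B(x,r)}$ belongs to $H^1(\mathcal O)$. Put $I(k)=\int v_k$ and $a(k)=|\{v_k>0\}|$. Testing the equation with $v_k$ gives $\|\nabla v_k\|^2\le CI(k)$. The Hölder and Sobolev inequalities give $I(k)\le Ca(k)^{3/4}\|\nabla v_k\|$. Thus $I(k)\le Ca(k)^{3/2}$.

Since $I'=-a$ almost everywhere, $I^{1/3}$ decreases at a rate bounded below until it vanishes. As $I(k_0)\le Cr^3$, we obtain $u\le k_0+Cr$ on $B(x,r)\cap\mathcal O$. The same argument applies to $-u$. The oscillation of $u$ on $B(x,\varrho)\cap\mathcal O$ is therefore at most $C|\log\varrho|^{-1/2}$. Symmetry of $p_f$ gives the same bound in $y$. $\square$

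**Lemma B.3.** *Let $d=2$. Suppose that $p_f\le C_0$ on $\mathcal F$ and $p_{f_0}\ge1/4$. Almost surely,*
$$n^{-1}(\ell_n(f)-\ell_n(f_0))\le-\frac{\|p_f-p_{f_0}\|^2}{4C_0}+o(1)\qquad\text{uniformly on }\mathcal F,$$
$$n^{-1}(\ell_n(f)-\ell_n(f_0))\ge-4\|p_f-p_{f_0}\|^2-o(1)\qquad\text{uniformly on }\{f:p_f\ge1/4\}.$$

*Proof.* The chain of consecutive pairs is stationary and ergodic, with marginal density $p_{f_0}$. By the Arzelà–Ascoli theorem, its ergodic averages converge uniformly over any bounded equicontinuous class. By Lemma B.2, this applies to the functions $\sqrt{p_f/p_{f_0}}$, and to $\log(p_f/p_{f_0})$ when $p_f\ge1/4$.

For the first bound, use $\log z\le2(\sqrt z-1)$ and
$$2\iint\big(\sqrt{p_fp_{f_0}}-p_{f_0}\big)=-\|\sqrt{p_f}-\sqrt{p_{f_0}}\|^2\le-\frac{\|p_f-p_{f_0}\|^2}{4C_0}.$$
For the second, use $\iint p_{f_0}\log(p_{f_0}/p_f)\le\iint(p_f-p_{f_0})^2/p_f$. $\square$
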